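\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb,hyperref}

\newcommand{\emphpoint}[1]{\medskip\par\noindent\textit{#1}\par\medskip}
\newcommand{\noproof}{\hfill\qedsymbol}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\MdR}{\M_{\mathrm{dR}}}
\newcommand{\MB}{\M_{\mathrm{B}}}
\newcommand{\MHod}{\M_{\mathrm{Hod}}}
\newcommand{\sL}{\mathcal{L}}
\newcommand{\sH}{\mathcal{H}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sP}{\mathcal{P}}
\newcommand{\sK}{\mathcal{K}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\hit}{\mathfrak{h}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\diag}{diag}
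\DeclareMathOperator{\Hess}{Hess}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\labelenumi}{(\roman{enumi})}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}

\begin{document}

\title[An Ax--Schanuel inequality]{The Riemann--Hilbert correspondence
satisfies an Ax--Schanuel inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $X$ be a compact Riemann surface of genus at least two and let $G$
be a connected complex reductive group.  Taking monodromy identifies
the moduli space $\MdR$ of holomorphic $G$-connections on $X$ with the
character variety $\MB$ of $\pi_1X$.  Both are algebraic varieties, but
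this identification, the \emph{Riemann--Hilbert correspondence}, is
transcendental.  We therefore have a single complex space $\M$ with two
algebraic structures, called \emph{de Rham} and \emph{Betti}.  A basic
problem is to understand how an algebraic condition on a differential
equation can interact with an algebraic condition on its monodromy.

Questions of this kind were raised by Simpson \cite{Sim90}.  For
$G=\C^*$ the correspondence is built from exponential maps of
commutative algebraic groups.  In that case Simpson classified the sets
that are algebraic in both senses \cite{Sim93}, and Pila and Tsimerman
have recently studied the Ax--Schanuel problem \cite{PT}.

For non-abelian groups, the bounds on intersections that we know of
concern particular pairs of subvarieties.  Faltings showed that the
$\C\PP^1$-structures on $X$ with real holonomy are isolated
\cite{Fal83}.  Dumas proved the same for those whose holonomy extends
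over a $3$-manifold bounded by $X$, and deduced that Thurston's
skinning maps are finite-to-one \cite{Dum}.  Baba treated pairs of
$\C\PP^1$-structures with equal holonomy \cite{Baba}, and Dimakis and
Wentworth have extended Faltings' discreteness theorem to
$\SL_n$-opers \cite{DW}.

We prove a bound that holds for every group and every system of
algebraic conditions.  Let $\Gamma\subset\MdR\times\MB$ be the graph of
the correspondence.

\begin{bigthm}
\label{thm:main}
Every algebraic subset $Y\subset\MdR\times\MB$ satisfies
$$ \dim(Y\cap\Gamma)\leq\tfrac12\dim Y. $$
That is, on any irreducible analytic germ $W\subset\M$, the algebraic
functions of the connection and of its monodromy together generate a
field of transcendence degree at least $2\dim W$ over $\C$.
\end{bigthm}

For the graph of $\exp:\C^n\to(\C^*)^n$ the same inequality is a
consequence of Ax's theorem \cite{Ax}.  Proofs of that theorem and its
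generalizations use a differential equation satisfied by the map, or
its periodicity.  Neither is available to us here.

Ax's theorem also describes the intersections whose dimension is larger
than expected.  We do not obtain such a description.  We do show that
for coisotropic subvarieties there are no such intersections.

\subsection*{The intersection problem}
Theorem \ref{thm:main} comes from a stronger statement involving
Goldman's holomorphic symplectic form on $\M$.  For a subvariety
$Z\subset\M$, let $\rk Z$ be the generic rank of the restriction of
this form to $Z$, so that $\rk Z\leq\dim Z$.  Section \ref{sec:rank}
gives a definition that also applies inside the singular locus.

\begin{bigthm}
\label{thm:relative}
Let $A\subset\MdR$ be a locally closed algebraic subset, and let
$Y\subset A\times\MB$ be a closed algebraic subset with fibers
$Y_p\subset\MB$.  Then
$$ 2\dim(Y\cap\Gamma)\leq\rk A+\max_{p\in A}\,\rk Y_p. $$
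\end{bigthm}

An irreducible subvariety $Z$ is \emph{isotropic} if $\rk Z=0$, and
\emph{coisotropic} if $\rk Z=2\dim Z-\dim\M$.  Hypersurfaces,
Lagrangian subvarieties, and general level sets of Poisson commuting
functions are all coisotropic.  Taking $Y=A\times B$ gives:

\begin{bigthm}[Intersection Theorem]
\label{thm:intersection}
If $A\subset\MdR$ and $B\subset\MB$ are algebraic subvarieties, then
$$ 2\dim(A\cap B)\leq\rk A+\rk B. $$
In particular:
\begin{enumerate}
\item If $A$ and $B$ are isotropic, then $A\cap B$ is discrete.
\item If $A$ and $B$ are coisotropic, then every component of $A\cap B$
has dimension at most $\dim A+\dim B-\dim\M$.
\end{enumerate}
\end{bigthm}

These theorems remain true when $X$ has several components, each of
genus at least two.  Dumas' intersection theorem \cite[Thm.~B]{Dum} is
statement (i) for $G=\SL_2$ and one pair of subvarieties.  He observed
that both members of this pair are Lagrangian, and suggested that the
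symplectic geometry might explain the discreteness.  Theorem
\ref{thm:intersection} shows that being isotropic and algebraic is
enough, although our argument is global, like his.

\subsection*{Steps to the intersection theorem}
We outline the proof for a component $W$ of $A\cap B$, where $\rk A=2a$
and $\rk B=2b$.  Let $r$ denote the size of a connection, so that
traces of its monodromy are at most $e^{Cr}$.  The idea is to give the
determinant line bundle $\sL$ on $\M$ two metrics, one from each
algebraic structure, and to show that their ratio is at least
$e^{cr^2}$.  For $G=\C^*$ this is the Gaussian factor in the growth of
a theta function.

\emphpoint{Step 1. On a slice of codimension $a$, the bundle $\sL^{-1}$
has a section.}

The Chern class of $\sL$ is a multiple of the symplectic class, so its
$(a+1)$-st power vanishes on $A$.  Intersection theory on Simpson's
compactification then shows that the divisor at infinity is big on a
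general slice of $A$ of codimension $a$.  On such a slice, a power of
$\sL^{-1}$ has a section $s$ of polynomial growth.

\emphpoint{Step 2. The representations in $B$ extend over a
$3$-manifold.}

By the theory of $K_2$ of a field, a generic point of $B$ extends over
a $3$-manifold $N$ whose boundary consists of $X$ and some tori.  A
volume integral over $N$ defines a second metric $\|\cdot\|_N$ on
$\sL$, whose curvature is read off from the tori.  Up to errors that we
can absorb, this curvature has at most $b$ positive eigenvalues.

\emphpoint{Step 3. The section decays like a Gaussian.}

The two metrics differ by the energy of an equivariant map to a
symmetric space, which has order $r^2$, and by the volume integral.  We
show that the volume is small in comparison, because the map can be
chosen nearly harmonic.  Thus $-\log\|s\|_N$ grows at least like $r^2$.

\emphpoint{Step 4. The minimum principle.}

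After a correction, the function $-\log\|s\|_N$ attains a minimum on
the slice of $W$.  At that point its Levi form must have at least
$\dim W-a$ nonnegative eigenvalues, and so $\dim W-a\leq b$.

\subsection*{Applications and complements}

Let $M$ be a compact oriented $3$-manifold with no sphere boundary
components.  Suppose that the union $\partial_0M$ of its non-torus
boundary components is nonempty, and let $X$ be a complex structure on
the oriented surface $\partial_0M$.  For semisimple $G$, let
$\sH_X\subset\M$ be the set of $G$-opers on $X$.  Let $\sE_M\subset\MB$
be the Zariski closure of the set of restrictions of those
representations $\pi_1M\to G$ that are unipotent modulo the center on
each boundary torus.

\begin{bigthm}
\label{thm:opers}
For every connected complex semisimple group $G$, the set
$\sH_X\cap\sE_M$ has no accumulation point in $\M$.
\end{bigthm}

The case $G=\SL_2$ is the result from which the finiteness of fibers of
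skinning maps is derived in \cite{Dum}.  In Section
\ref{sec:applications} we also show that along any $k$-parameter family
of $\SL_n$-opers there are $2k$ traces that are algebraically
independent over the coefficients of the equation, and we extend
Theorem \ref{thm:main} to smooth projective varieties of any dimension.

The bounds are sharp.  If $X\to X'$ is a finite unbranched covering,
then the connections pulled back from $X'$ form a subvariety $Z$ that
is algebraic in both senses.  Equality holds in Theorem \ref{thm:main}
for $Y=Z\times Z$, and in Theorem \ref{thm:intersection} for $(Z,Z)$
and $(\sH_X,Z)$.

Several ingredients have close antecedents.  The functional of Step 2
is a Wess--Zumino--Witten action, and is closely related to Donaldson's
functional \cite{Don}.  In rank two, the link between such actions,
hyperbolic volume, and line bundles over deformation spaces appears in
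\cite{Kra} and \cite{GM}.  The relation between $K_2$, volume, and the
symplectic form is developed in \cite{CCGLS} and \cite{FG}.  Linear
simplices of Hermitian matrices are used in \cite{Ham} to describe the
Borel regulator.  Step 4 is an argument in the style of the
$q$-convexity theory of Andreotti and Grauert.

\subsection*{Structure of the paper}
Section \ref{sec:prelim} collects facts about the moduli spaces.
Sections \ref{sec:derham}--\ref{sec:minimum} carry out the four steps
for connected $X$ and $G=\SL_n$.  Section \ref{sec:general} removes
these restrictions and completes the proofs of Theorems
\ref{thm:main}--\ref{thm:intersection}.  Section \ref{sec:applications}
contains the applications.

\section{Preliminaries}
\label{sec:prelim}

Until Section \ref{sec:general} we assume that $X$ is connected and
that $G=\SL_n$ with $n\geq5$.  We refer to \cite{Sim94} for the moduli
spaces and the analytic isomorphism between them.  The letters $c$ and
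$C$ denote positive constants that may change from line to line.

\subsection{Families and symplectic rank}
\label{sec:rank}

A \emph{family} over a complex manifold $P$ is a holomorphic bundle $E$
on $X\times P$ with a connection along $X$ that is given, locally in
$P$, by a holomorphic map $P\to\Hom(\pi_1X,\SL_n)$.  It has a
classifying map $\chi:P\to\M$.  A vector $v\in T_pP$ determines a class
$[v]\in H^1(X,\End E_p)$ with coefficients in the local system, and
Goldman's form \cite{Gol} is the holomorphic $2$-form
$$ \Omega_P(v,v')=\int_X\tr([v]\wedge[v']). $$
For $Z\subset\M$, we define $\rk Z$ to be the largest rank of
$\Omega_P$ at any point of any family with $\chi(P)\subset Z$.  It is
an even integer, and it is monotone under inclusion.

\begin{lem}\mbox{}
\label{lem:families}
\begin{enumerate}
\item The form $\Omega_P$ depends only on the map $\chi:P\to\M$.
\item Let $Z$ be an irreducible reduced complex space with a
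holomorphic map to $\M$.  There is a proper surjection $P\to Z$ from a
connected complex manifold such that $P\to Z\to\M$ classifies a family.
If $Z$ is smooth, then $H^*(Z,\Q)\to H^*(P,\Q)$ is injective.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Over a polydisk, a family is a representation over the field of
meromorphic functions.  Two such representations with equal characters
have the same Jordan--H\"older factors over a finite extension of this
field.  On a smaller open set they are therefore holomorphically
conjugate to block triangular families with the same diagonal blocks,
up to order.  Conjugation does not change $\Omega_P$, and the trace of
a product of block triangular matrices involves only the diagonal
blocks.  So the two forms agree on an open set, and hence on the
polydisk.

(ii) Consider tuples $(\rho,v_1,\dots,v_n)$, where $\rho$ is a
representation and the vectors $v_j$ generate $\C^n$ as a
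$\pi_1X$-module.  The group $\GL_n$ acts freely on these.  The quotient
carries a universal family, and it is projective and surjective over
$\MB$ (see \cite{King}).  Take a component of its fiber product with
$Z$ that maps onto $Z$, and let $P$ be a resolution of this component.
Let $j=\dim P-\dim Z$ and let $\eta$ be the pullback to $P$ of a
relatively ample class.  If $Z$ is smooth, then multiplication by
$\eta^j$ followed by the Gysin map is a left inverse of
$H^*(Z,\Q)\to H^*(P,\Q)$, up to a positive factor.
\end{proof}

\begin{cor}
\label{cor:rank}
Let $Z\subset\M$ be an irreducible locally closed analytic subset.
Then $\rk Z\leq\dim Z$, and every nonempty open subset of $Z$ has the
same rank as $Z$.
\end{cor}

\begin{proof}
Take $P\to Z$ as in the lemma.  By Sard's theorem, the classifying map
$P'\to Z$ of any other family lifts to $P$ near a dense set of points.
By (i), the form $\Omega_{P'}$ is pulled back from $\Omega_P$ near
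these points.  So $\rk Z$ is the generic rank of $\Omega_P$, which is
attained over every open subset of $Z$.  Near a general point the map
$P\to Z$ is a submersion with a local section, and there (i) shows that
$\Omega_P$ is pulled back from $Z$.
\end{proof}

In particular, if $Z$ meets the locus of irreducible representations,
then $\rk Z$ is the generic rank of the symplectic form on $Z$.

\subsection{The determinant line bundle}

Fix a conformal metric and a square root $K_X^{1/2}$ of the canonical
bundle.  A holomorphic bundle $E$ on $X\times P$ determines the line
bundle $\sL=\det R\Gamma(X,E\otimes K_X^{1/2})^{-1}$ on $P$.  A smooth
Hermitian metric $h$ on $E$ gives a smooth \emph{Quillen metric}
$\|\cdot\|_h$ on $\sL$ and its powers, whose value at $p$ depends only
on $(E_p,h_p)$.

\begin{thm}[\cite{Qui}, \cite{BGS}]
\label{thm:quillen}
The Chern form of the Quillen metric is
$c_1(\sL,\|\cdot\|_h)=-\int_X\ch_2(E,h)$. \noproof
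\end{thm}

For a family, we may also compute the class $\ch_2(E)$ with a
connection that extends the flat one along $X$.  Only the mixed
components of its curvature contribute to the fiber integral, and they
represent the classes $[v]$.  Hence
\begin{equation}
\label{eqn:chern}
c_1(\sL)\ \text{is a constant multiple of}\ [\Omega_P]\in H^2(P,\C).
\end{equation}

\subsection{Simpson's compactification}
\label{sec:compactification}

For $\lambda\in\C$, a \emph{$\lambda$-connection} is an operator
$\nabla:E\to E\otimes K_X$ with
$\nabla(fe)=\lambda\,e\otimes df+f\nabla e$.  If $\lambda\neq0$ then
$\lambda^{-1}\nabla$ is a connection, and if $\lambda=0$ then $\nabla$
is a Higgs field.  Let $R$ be the fine moduli space of semistable
$\SL_n$ $\lambda$-connections with a frame at a base point.  It has a
good quotient $\MHod=R/\!\!/\SL_n$, on which $\C^*$ acts by scaling
$(\lambda,\nabla)$.  Let $\MHod^*$ and $R^*$ be the complements of the
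nilpotent Higgs bundles.

\begin{thm}[{Simpson \cite[Sec.~11]{Sim97}}]
\label{thm:simpson}
The geometric quotient $\overline\M=\MHod^*/\C^*$ is a complete
variety, and it contains $\MdR$ as the open set $\lambda\neq0$.
\noproof
\end{thm}

The bundle $\sL$ descends from $R$ to $\MHod$ by Kempf's lemma
\cite[Thm.~2.3]{DN}.  Indeed, for each stable summand $E'$ of a
polystable object, $E'\otimes K_X^{1/2}$ has Euler characteristic zero,
so automorphisms act trivially on $\sL$.  For any family, $\chi^*\sL$
is canonically the determinant bundle of the family.  On the moduli
space of Higgs bundles $\sL$ is ample, a power of it being the
polarization from which that space is constructed
(\cite[Part~II, Sec.~6]{Sim94}, see also \cite{Fal93}).

The action of $\C^*$ on $\MHod^*$ has finite stabilizers and lifts to
$\sL$.  We fix a sufficiently divisible integer $m>0$, so that $\sL^m$
descends to a line bundle $L$ on $\overline\M$ and $\lambda^m$ defines
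an effective Cartier divisor $D$.  Its support is
$|D|=\overline\M\setminus\MdR$.  The polynomials of weight $m$ in the
coefficients of the characteristic polynomial of the Higgs field give
the projectivized Hitchin map $\hit$ from $|D|$ to a projective space.
By construction,
\begin{equation}
\label{eqn:hitchin}
\sO(D)|_{|D|}=\hit^*\sO(1),\quad\text{and $L$ is ample on the fibers
of $\hit$.}
\end{equation}
In particular $D$ is nef.

Fix continuous metrics $\|\cdot\|$ on $L$ and $\sO(D)$ over
$\overline\M$.  If $s_D$ is the section defining $D$, the \emph{size}
of a point of $\M$ is
$$ r=\|s_D\|^{-1/m}, $$
scaled so that $r\geq2$.  On compact subsets of $R^*$ it is comparable
to $|\lambda|^{-1}$.

\section{The de Rham side: Slices and sections}
\label{sec:derham}

In this section we use the rank of a de Rham subvariety to produce
sections of $L^{-1}$ on its slices.

\subsection{The divisor at infinity}
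Let $A\subset\MdR$ be a closed irreducible subvariety of dimension
$d\geq1$ and rank $2a$.  Note that $a<d$.  Choose a smooth projective
variety $\hat A$ and a morphism $\hat A\to\overline\M$ that is
birational onto the closure $\overline A$.  Let $\Delta$ be the
pullback of $D$, and let $\mathcal A$ be a very ample divisor on
$\hat A$.

\begin{lem}
\label{lem:nef}
The intersection number $\Delta^{d-a}\cdot\mathcal A^a$ is positive.
\end{lem}

\begin{proof}
Since $\MB$ is affine, $A$ is not compact.  So
$\partial A=\overline A\cap|D|$ is nonempty and has pure dimension
$d-1$.  Let $e=\dim\hit(\partial A)$.  We claim that $e\geq d-a-1$.

The number $D^{e+1}\cdot L^{d-e-1}\cdot[\overline A]$ is a combination,
with positive coefficients, of the numbers $D^e\cdot L^{d-e-1}\cdot[Z]$
for the components $Z$ of $\partial A$.  By \eqref{eqn:hitchin} such a
term is zero if $\dim\hit(Z)<e$ and positive if $\dim\hit(Z)=e$.  Thus
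on $\hat A$ we have
\begin{equation}
\label{eqn:positive}
\Delta^{e+1}\cdot L^{d-e-1}>0.
\end{equation}

Apply Lemma \ref{lem:families}(ii) to the manifold
$\hat A\setminus|\Delta|$.  On the resulting family
$\Omega_P^{a+1}=0$.  By \eqref{eqn:chern} and injectivity on
cohomology, $c_1(L)^{a+1}$ vanishes in
$H^*(\hat A\setminus|\Delta|,\Q)$.  If the claim fails, then the same
is true of $c_1(L)^{d-e-1}$, so the Poincar\'e dual of this class on
$\hat A$ comes from $H_*(|\Delta|,\Q)$.  But $c_1(\Delta)^{e+1}$
restricts to zero on $|\Delta|$, since there it is pulled back from the
$e$-dimensional variety $\hit(\partial A)$.  This contradicts
\eqref{eqn:positive} and proves the claim.

Finally, $\Delta^{d-a}\cdot\mathcal A^a$ is a combination, with
positive coefficients, of the nonnegative numbers
$\Delta^{d-a-1}\cdot\mathcal A^a\cdot[\Delta_j]$ for the components
$\Delta_j$ of $\Delta$.  By the claim, the term is positive when the
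image of $\Delta_j$ under $\hit$ has dimension $e$.
\end{proof}

\subsection{Construction of the slice}

\begin{prop}
\label{prop:slice}
Let $W\subset\M$ be an irreducible closed analytic set with Zariski
closure $A$ in $\MdR$.  Suppose that $\rk A=2a$ and $\dim W>a$, and let
$A^0\subset A$ be nonempty and Zariski open.  Then there are an
algebraic set $F$, a proper morphism $\chi:F\to\MdR$, a regular map
$f=(f_0,\dots,f_l):F\to\C^{l+1}$, a regular section $s$ of
$\chi^*L^{-1}$, and an irreducible closed analytic set
$W'\subset\chi^{-1}(W)$ such that:
\begin{enumerate}
\item $\dim W'\geq\dim W-a$, and $W'$ meets $F^0=\{f_0\neq0\}$.
\item The map $f$ is an isomorphism from $F^0$ to a locally closed
algebraic set, $s$ has no zeros on $F^0$, and $\chi(F^0)\subset A^0$.
\item On $F$ we have $\log|f_j|\leq C\log r$ and
$\log\|s\|\leq C\log r$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose $a+1$ general sections of $\mathcal A$ and blow up their common
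zeros.  This gives a smooth projective variety $\hat A_1\to\hat A$ with
a morphism $\varpi:\hat A_1\to\PP^a$.  Its generic fiber is a
geometrically irreducible complete intersection, on which $\Delta$ is
nef and, by Lemma \ref{lem:nef}, big.  By Kodaira's lemma, any line
bundle on $\hat A_1$ acquires a nonzero section on the generic fiber
after twisting by a large multiple of $\Delta$.  The direct image of
this twist under $\varpi$ then has nonzero sections over an affine
chart $\C^a\subset\PP^a$.  So every line bundle on $\hat A_1$ has a
nonzero regular section over
$$ V=\varpi^{-1}(\C^a)\setminus|\Delta|. $$

Let $s$ be such a section of $L^{-1}$.  Applying the same fact to ideal
sheaves of divisors, we see that every proper algebraic subset of $V$
lies in the zero set of a nonzero regular function, and that every
rational function on $V$ is a quotient of regular ones.  Choose regular
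functions $f_1,\dots,f_l$ that generate the function field.  On some
nonempty Zariski open set $V^0$ they define an embedding, $s$ has no
zeros, and the natural map $\chi:V\to A$ is an open embedding into
$A^0$.  Let $f_0\neq0$ be a regular function that vanishes on
$V\setminus V^0$.

As $W$ is Zariski dense in $A$, there is a point $w\in V$ with
$f_0(w)\neq0$ and $\chi(w)\in W$.  Let
$F=\varpi^{-1}(\varpi(w))\setminus|\Delta|$, which is proper over
$\MdR$, and let $W'$ be a component of $F\cap\chi^{-1}(W)$ through $w$.
Near $w$ this intersection is cut out of $W$ by $a$ equations, which
gives (i).  Property (ii) holds by construction.  Property (iii) holds
because on the compact fiber $\varpi^{-1}(\varpi(w))$ the $f_j$ and $s$
have poles only along $\Delta$.
\end{proof}

\section{The Betti side: Bounding manifolds and curvature}
\label{sec:betti}

We now construct a metric on $\sL$ from the Betti structure and bound
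the number of positive eigenvalues of its curvature.

\subsection{Extension over a $3$-manifold}

We use the following theorem of Steinberg and Matsumoto.  It is the
statement that $K_2$ of a field is generated by symbols; see
\cite[Secs.~5, 8, 9]{Mil}.

\begin{thm}
\label{thm:symbols}
Let $K$ be an infinite field and $n\geq5$.  Then $H_2(\SL_n(K),\Z)$ is
generated by the images of the fundamental class of $\Z^2$ under
homomorphisms from $\Z^2$ to the diagonal subgroup. \noproof
\end{thm}

\begin{prop}
\label{prop:bordism}
Let $Y'$ be an irreducible affine variety with a morphism to $\MB$.
There are a nonzero $g\in\C[Y']$, a smooth irreducible finite \'etale
cover $U$ of $\{g\neq0\}$, a compact connected oriented $3$-manifold
$N$, and a representation $\rho:\pi_1N\to\SL_n(\C[U])$ such that:
\begin{enumerate}
\item $\partial N=X\sqcup T$ as oriented surfaces, where $T$ is a union
of tori.
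\item The restriction of $\rho$ to $X$ is semisimple at every point of
$U$, and its classifying map is $U\to Y'\to\MB$.
\item The restriction of $\rho$ to each torus is diagonalizable over
$\C[U]$.
\end{enumerate}
\end{prop}

\begin{proof}
Over a finite extension $K$ of $\C(Y')$, the generic point of $Y'$
gives the character of a representation $\pi_1X\to\SL_n(K)$ that is a
sum of absolutely irreducible ones.  Oriented bordism agrees with
homology in degree two.  So by Theorem \ref{thm:symbols} this
representation extends over a manifold $N$ as in (i), and is
diagonalizable on the tori.  We make $N$ connected by taking connected
sums.  Let $U$ be the normalization of $\{g\neq0\}$ in $K$.  Only
finitely many elements of $K$ are involved, and irreducibility is an
open condition, so all the assertions hold for a suitable $g$.
\end{proof}

These properties persist if $g$ is replaced by a nonzero multiple.  We
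call this \emph{shrinking} $U$.

\subsection{The action and its Levi form}

Let $E$ be the family of flat bundles on $N$ defined by $\rho$.  In a
flat frame, a Hermitian metric $h$ on $E_p$ is a positive Hermitian
matrix $H$, and
$$ \vartheta=H^{-1}dH $$
is a well-defined $\End E_p$-valued $1$-form on $N$.  It satisfies
$d\vartheta=-\vartheta\wedge\vartheta$.  Fix flat metrics on the tori.
We call $h$ \emph{standard} if, on $T$, the rank one summands given by
Proposition \ref{prop:bordism}(iii) are orthogonal and the diagonal
entries of $\vartheta$ are harmonic forms.  Standard metrics exist, can
be chosen to vary smoothly with $p$, and form a path connected space.
The \emph{action} of a standard metric is the real number
\begin{equation}
\label{eqn:action}
\Psi(h)=\frac i2\int_X\tr(\vartheta^{1,0}\wedge\vartheta^{0,1})
-\frac i6\int_N\tr\vartheta^3 .
\end{equation}
Its first term is nonnegative, and we call it the \emph{energy}.

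Locally on $U$ we can write $\vartheta|_T=\zeta+\bar\zeta$, where
$\zeta\in H^1(T,\C^n)$ depends holomorphically on $p$.  Up to sign, the
periods of $\zeta$ are logarithms of the eigenvalues of the monodromy
on $T$.  The derivative of $\zeta$ is a globally defined holomorphic
$1$-form $\alpha$ on $U$ with values in $H^1(T,\C^n)$.  Its components
are logarithmic derivatives of units of $\C[U]$.  Let
$\langle\zeta,\zeta'\rangle=\int_T\tr(\zeta\wedge\zeta')$, an
alternating form defined over $\R$, and consider the Hermitian form
\begin{equation}
\label{eqn:Q}
Q(v)=\frac i2\,\bigl\langle\,\overline{\alpha(v)},\alpha(v)\bigr\rangle,
\qquad v\in T^{1,0}U .
\end{equation}

\begin{prop}\mbox{}
\label{prop:curvature}
\begin{enumerate}
\item The Goldman form of $E|_X$ is
$\Omega_U(v,v')=-\langle\alpha(v),\alpha(v')\rangle$.
\item For nonzero $s\in L^{-1}_p$, the number
$$ \Theta(s)=\Psi(h)-\frac{2\pi}{m}\log\|s\|_h^2 $$
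does not depend on the standard metric $h$ on $E_p$.
\item If $s$ is a local nonvanishing holomorphic section of $L^{-1}$ on
$U$, then $\Theta(s)$ is smooth and its Levi form is $Q$.
\end{enumerate}
\end{prop}

The metric of the introduction is thus defined by
$\Theta(s)=-\frac{2\pi}m\log\|s\|_N^2$.

\begin{proof}
Choose a smooth family of standard metrics, and use frames that are
flat along $N$ and holomorphic along $U$.  Let $d$ denote the
differential along $N$, and let $w$ be a coordinate on a disk in $U$.
Put $\sigma=H^{-1}\partial_wH$.  A change of frame $k(w)$ replaces
$\sigma$ by $k^{-1}\sigma k+k^{-1}\partial_wk$.  So $d\sigma$ and
$\partial_{\bar w}\sigma$ are globally defined, and $d\sigma$
represents the class $[\partial_w]$ up to a fixed sign.  We have
$$ \partial_w\vartheta=d\sigma+[\vartheta,\sigma], $$
and $d\sigma=\alpha(\partial_w)$ on $T$.  Statement (i) is now Stokes'
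theorem on $N$ for the closed form $\tr(d\sigma\wedge d\sigma')$.

The commutator does not contribute to derivatives of traces.  Therefore
\begin{align*}
\partial_w\tr(\vartheta^{1,0}\wedge\vartheta^{0,1})
&=\tr\bigl((\vartheta^{1,0}-\vartheta^{0,1})\wedge d\sigma\bigr),\\
\partial_w\,\tfrac13\tr\vartheta^3
&=\tr(d\sigma\wedge\vartheta^2)=-d\tr(\vartheta\wedge d\sigma),
\end{align*}
and Stokes' theorem gives
$$ \partial_w\Psi=i\int_X\tr(\vartheta^{1,0}\wedge d\sigma)
+\frac i2\langle\zeta+\bar\zeta,\alpha(\partial_w)\rangle. $$
Let $z$ be a coordinate on $X$, and write
$F_{x\bar y}=\partial_{\bar y}(H^{-1}\partial_xH)$ for $x,y\in\{z,w\}$.
We apply $\partial_{\bar w}$ and integrate by parts on $X$ to obtain
$$ \partial_{\bar w}\partial_w\Psi
=\int_X\tr(F_{z\bar w}F_{w\bar z}-F_{z\bar z}F_{w\bar w})\,
i\,dz\wedge d\bar z+Q(\partial_w). $$
The Chern connection of $(E,h)$ over the product of $X$ with the disk
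has curvature $-\sum F_{x\bar y}\,dx\wedge d\bar y$.  So the last
integral, multiplied by $i\,dw\wedge d\bar w$, equals
$-4\pi^2\int_X\ch_2(E,h)$.  By Theorem \ref{thm:quillen} this is also
$i\partial\bar\partial$ of $\frac{2\pi}m\log\|s\|_h^2$.  This proves
(iii) for any smooth family of standard metrics.

For (ii), apply the same computation to the constant family $E_p$ over
$\C$ and a constant section $s$.  Given standard metrics $h_0$ and
$h_1$, use a family of standard metrics equal to $h_0$ at $w=0$ and to
$h_1$ for $|w|\geq1$.  The resulting function of $w$ is harmonic and is
constant for $|w|\geq1$, so it is constant.
\end{proof}

\subsection{The index at infinity}
\label{sec:index}

Suppose now that $U\to S$ is a dominant morphism of varieties and that
$\Omega_U$ has rank at most $2b$ on its general fibers.  By weak
toroidalization \cite[Thm.~1.1]{ADK}, this morphism has a birational
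model $\overline U\to\overline S$ with the following properties.  Both
varieties are smooth and projective, and carry simple normal crossing
boundary divisors.  The morphism is toroidal for these divisors.  The
boundary of $\overline U$ contains the zeros and poles of the
eigenvalues of the monodromy on $T$.

Let $\mathcal T_{\overline U}$ and $\mathcal T_{\overline S}$ be the
logarithmic tangent bundles.  Since the morphism is toroidal and
dominant, its derivative
$\mathcal T_{\overline U}\to\mathcal T_{\overline S}$ is surjective at
every point.  The forms $\alpha$, $\Omega_U$ and $Q$ extend smoothly to
$\mathcal T_{\overline U}$.

Choose Hermitian metrics $\Lambda$ on $\mathcal T_{\overline U}$ and
$\Lambda'$ on $\mathcal T_{\overline S}$, and let $\omega$ be the
Fubini--Study metric of a projective embedding of $\overline U$.  We
regard $\Lambda'$ and $\omega$ as semipositive Hermitian forms on
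$\mathcal T_{\overline U}$.

\begin{lem}
\label{lem:index}
For every $\epsilon>0$ there is a $t_0$ such that the form
$Q-\epsilon\Lambda-t_0(\omega+\Lambda')$ has at most $b$ nonnegative
eigenvalues at each point of $\overline U$.
\end{lem}

\begin{proof}
Otherwise there are subspaces of dimension $b+1$ on which
$Q\geq\epsilon\Lambda+t(\omega+\Lambda')$, with $t\to\infty$.  By
compactness we obtain a limit subspace at some $p\in\overline U$.  It
lies in $V_0=\ker\omega\cap\ker\Lambda'$, and $Q$ is positive definite
on it.

Take local coordinates in which the boundary components through $p$ are
$z_1=0,\dots,z_k=0$.  At $p$ the kernel of $\omega$ has the basis
$z_j\,\partial/\partial z_j$, $j\leq k$, which gives it a real
structure.  The derivative maps it to the analogous subspace of
$\mathcal T_{\overline S}$ by an integer matrix, so $V_0$ is defined
over $\R$.  The restriction of $\alpha$ to $V_0$ is also defined over
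$\R$, because its values on the basis vectors are orders of vanishing.
By \eqref{eqn:Q} and Proposition \ref{prop:curvature}(i), the form
$\Omega_U$ is real on $V_0$ and
$$ Q(v)=-\tfrac i2\,\Omega_U(\bar v,v)\qquad\text{for }v\in V_0. $$
Conjugation reverses the sign of this form, so exactly half of its
nonzero eigenvalues are positive.

The kernel of $\Lambda'$ is a subbundle of $\mathcal T_{\overline U}$.
On it $\Omega_U$ has rank at most $2b$ generically, and therefore
everywhere.  So $Q$ has at most $b$ positive eigenvalues on $V_0$,
which is a contradiction.
\end{proof}

\section{Growth of the action}
\label{sec:growth}

We keep the notation of Proposition \ref{prop:bordism}.  Choose
generators $\phi_j$ of the algebra $\C[U]$ and set
$$ u=\log\Bigl(3+\sum|\phi_j|^2\Bigr). $$
This is a proper function on $U$ with $u\geq1$, and every
$\phi\in\C[U]$ satisfies $\log|\phi|\leq Cu$.  This section is devoted
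to the following estimate.

\begin{thm}
\label{thm:gaussian}
There are constants $c,C>0$ such that, at every $p\in U$ and for every
nonzero $s\in L_p^{-1}$,
$$ \Theta(s)\geq c\,r^2-Cu-\frac{2\pi}m\log\|s\|^2. $$
\end{thm}

\subsection{Volumes of linear joins}

Let $\sP$ be the convex cone of positive Hermitian matrices, with the
Riemannian metric $|\dot H|^2=\tr\bigl((H^{-1}\dot H)^2\bigr)$.  This is
a symmetric space of nonpositive curvature, on which $\GL_n$ acts by
linear isometries.  The form
$$ \nu=\tfrac13\tr\bigl((H^{-1}dH)^3\bigr) $$
is closed and invariant, and it does not change if $H$ is multiplied by
a positive function.  On three vectors with $H^{-1}\dot H=\vartheta_j$,
its value is $\tr(\vartheta_1[\vartheta_2,\vartheta_3])$.

For smooth simplices $\sigma,\sigma'$ in $\sP$, the \emph{join}
$\sigma*\sigma'$ is the chain
$(x,x',y)\mapsto(1-y)\sigma(x)+y\sigma'(x')$, $0\leq y\leq1$.  We write
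$[H_0,\dots,H_k]$ for a linear simplex.  By simultaneous
diagonalization, the length of $[H_0,H_1]$ is at most $\sqrt n$ times
the distance between its endpoints.

\begin{lem}
\label{lem:join}
For any smooth path $\gamma$ in $\sP$ and any $H_1,H_2\in\sP$,
$$ \Bigl|\int_{\gamma*[H_1,H_2]}\nu\,\Bigr|
\leq C\,\mathrm{length}(\gamma), $$
where $C$ depends only on $n$.
\end{lem}

\begin{proof}
Up to scale, the interior of the join is parameterized by
$H=\gamma(x)+e^{2y_1}H_1+e^{2y_2}H_2$ with $(y_1,y_2)\in\R^2$.  Since
$H\geq\gamma(x)$, the vector $\partial_xH$ is no longer at $H$ than
$\dot\gamma(x)$ is at $\gamma(x)$.  It is therefore enough to bound
$\int_{\R^2}|[\vartheta_1,\vartheta_2]|\,dy_1dy_2$ for fixed $x$, where
$\vartheta_j=H^{-1}\partial_{y_j}H$.

Let $J$ be the $3n\times n$ matrix with blocks $\gamma(x)^{1/2}$,
$e^{y_1}H_1^{1/2}$ and $e^{y_2}H_2^{1/2}$.  Then $H=J^*J$, and
$\Pi=JH^{-1}J^*$ is the orthogonal projection of $\C^{3n}$ onto the
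image of $J$.  Let $e_1,e_2$ be the coordinate projections onto the
last two blocks, and put $B_j=(1-\Pi)e_j\Pi$.  The isometry $J$ from
$(\C^n,H)$ onto its image carries $\vartheta_j$ to $2\Pi e_j\Pi$.  Since
$e_1e_2=0$, it carries $[\vartheta_1,\vartheta_2]$ to
$4(B_2^*B_1-B_1^*B_2)$, an alternating real bilinear function of $B_1$
and $B_2$.  We also have $\partial_{y_j}\Pi=B_j+B_j^*$.  Hence
$$ |[\vartheta_1,\vartheta_2]|
\leq C\,|\partial_{y_1}\Pi\wedge\partial_{y_2}\Pi|. $$
The real coordinates of $\Pi$ lie in $[-1,1]$, and they are rational
functions of $(e^{y_1},e^{y_2})$ whose degrees are bounded in terms of
$n$.  The area formula and B\'ezout's theorem, applied to each pair of
coordinates, now bound the integral of the right hand side.
\end{proof}

For a smooth map $H$ from a Riemannian surface to $\sP$, let $\tau$
denote its tension field.

\begin{lem}
\label{lem:cone}
Let $\sigma$ be a triangle in the surface, and let $\psi\geq0$ be a
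smooth compactly supported function equal to $1$ on $\sigma$.  Then for
every $H_0\in\sP$,
$$ \Bigl|\int_{H|_\sigma*[H_0]}\nu\,\Bigr|
\leq C\int\bigl(\psi|\tau|+|d\psi|\,|dH|\bigr), $$
where $C$ depends only on $n$.
\end{lem}

\begin{proof}
We may assume that $H_0=1$.  The integral on the left is
$\int_\sigma H^*\beta$, where $\beta$ is the smooth $2$-form on $\sP$
obtained by integrating $\nu$ along the rays $H+e^y$, $y\in\R$.

Suppose that $H=\diag(e^{x_1},\dots,e^{x_n})$ with distinct $x_j$.  We
represent a tangent vector $\dot H$ by the Hermitian matrix
$\xi=H^{-1/2}\dot HH^{-1/2}$, and we write $\xi^\circ$ for its
off-diagonal part.  Put $q_j=e^y/(e^{x_j}+e^y)$ and $p_j=1-q_j$.  Then
$$ \beta(\xi,\xi')=\sum_{j,k}\xi_{jk}\xi'_{kj}
\int_\R(q_j-q_k)\,p_jp_k\,dy. $$
If $q_j\geq q_k$, the integrand lies between $0$ and
$p_jq_j=dq_j/dy$.  So each integral has absolute value at most $1$, and
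$|\beta(\xi,\xi')|\leq|\xi^\circ|\,|\xi'^\circ|$.

Next consider the smooth, unitarily invariant function
$$ \varphi(H)=\sum_{j<k}2\log\cosh\frac{x_j-x_k}2 . $$
It is convex as a function of $(x_1,\dots,x_n)$, with bounded partial
derivatives $\varphi_j=\sum_k\tanh\frac{x_j-x_k}2$.  In particular
$|d\varphi|\leq C$.  Along the geodesic $H^{1/2}e^{t\xi}H^{1/2}$, second
order perturbation of eigenvalues gives
$\ddot x_j=\sum_{k\neq j}\coth\frac{x_j-x_k}2\,|\xi_{jk}|^2$ at $t=0$.
If $x_j>x_k$ then $\varphi_j-\varphi_k\geq2\tanh\frac{x_j-x_k}2$.
Therefore
$$ \Hess\varphi(\xi,\xi)\geq\sum_{j<k}(\varphi_j-\varphi_k)
\coth\frac{x_j-x_k}2\,|\xi_{jk}|^2\geq|\xi^\circ|^2 . $$
It follows that
$2|\beta(\xi,\xi')|\leq\Hess\varphi(\xi,\xi)+\Hess\varphi(\xi',\xi')$.
By unitary invariance and continuity this holds on all of $\sP$.  The
chain rule now gives
$$ 2|H^*\beta|\leq\operatorname{div}\operatorname{grad}(\varphi\circ H)
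-d\varphi(\tau). $$
Multiply by $\psi$ and integrate by parts.
\end{proof}

A Hermitian metric on a flat bundle over $N$ is an equivariant map
$H:\widetilde N\to\sP$.  From now on $\tau$ is the tension field of its
restriction to the boundary.

\begin{prop}
\label{prop:volume}
There is a constant $C_0$ such that every smooth Hermitian metric on
$E_p$, $p\in U$, satisfies
$$ \Bigl|\int_N\tr\vartheta^3\Bigr|\leq C_0\Bigl(\int_{\partial N}|\tau|
+\sup\bigl|\vartheta|_{\partial N}\bigr|+u(p)\Bigr). $$
\end{prop}

\begin{proof}
Fix a smooth triangulation of $N$ with ordered vertices, and a lift of
each simplex to $\widetilde N$.  Define an equivariant map $v\mapsto
H_v$ from the vertices of $\widetilde N$ to $\sP$ by sending the chosen
lifts of the vertices to the identity matrix.  For each edge $[v,v']$,
the segment $[H_v,H_{v'}]$ then has length at most $Cu(p)$.

The prism operator
$$ [v_0,\dots,v_k]\longmapsto\sum_j(-1)^j\,
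H|_{[v_0,\dots,v_j]}*[H_{v_j},\dots,H_{v_k}] $$
is an equivariant chain homotopy between $H$ and the piecewise linear
map with vertices $H_v$.  As $\nu$ is closed and invariant,
$\int_NH^*\nu$ is a signed sum of integrals over the linear tetrahedra
and over the prisms on the boundary triangles.

A linear tetrahedron is the join of two opposite edges, so it
contributes at most $Cu(p)$ by Lemma \ref{lem:join}.  The prism on a
boundary triangle has three terms.  The term $j=0$ is a linear
tetrahedron with the edge $[H_{v_1},H_{v_2}]$, so it also contributes
at most $Cu(p)$.  The term $j=1$ is bounded by Lemma \ref{lem:join}
with $\gamma=H|_{[v_0,v_1]}$.  The term $j=2$ is bounded by Lemma
\ref{lem:cone}, with a fixed cutoff function on $\partial\widetilde N$.
\end{proof}

\subsection{Nearly harmonic metrics}

\begin{lem}
\label{lem:metrics}
There is a constant $c_0>0$ with the following property.  For each
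$\delta>0$ there is a $C_\delta$ such that every semisimple flat
$\SL_n$-bundle on $X$, of size $r$, has a Hermitian metric $h$ for
which:
\begin{enumerate}
\item The energy is at least $c_0r^2-C_\delta$.
\item $\sup_X|\vartheta|\leq C_\delta r$ and
$\int_X|\tau|\leq\delta r^2+C_\delta$.
\item The metrics $\|\cdot\|_h$ and $\|\cdot\|$ on $L$ agree up to a
factor of $C_\delta$.
\end{enumerate}
\end{lem}

\begin{proof}
Every compact subset of a good quotient is the image of a compact set
of points with closed orbits \cite{Nee}.  Let $\widetilde R\to R^*$ be
a resolution of singularities.  Then there is a compact set
$\sK\subset\widetilde R$ that maps onto $\overline\M$, and whose points
with $\lambda\neq0$ define semisimple flat bundles.  Every semisimple
flat bundle arises in this way, and $r$ is comparable to
$|\lambda|^{-1}$ on $\sK$.

Let $h$ be any smooth metric on the universal bundle over
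$X\times\widetilde R$.  Property (iii) holds by compactness.  Let
$\partial_h$ be the $(1,0)$-part of the Chern connection along $X$, and
put $\Phi=\nabla-\lambda\partial_h$.  This is a smooth tensor on
$X\times\widetilde R$, and it is the Higgs field where $\lambda=0$.
Where $\lambda\neq0$ we have $\vartheta^{1,0}=-\Phi/\lambda$, which
gives the bound on $|\vartheta|$.  In a flat frame and a coordinate
$z=x+iy$, the equation $d\vartheta=-\vartheta\wedge\vartheta$ gives
$$ H^{-1}\tau\,d\mathrm{Area}
=2(\partial_{\bar z}\vartheta_z+\partial_z\vartheta_{\bar z})\,dx\,dy
=\bigl(4\,\partial_{\bar z}\vartheta_z
-2[\vartheta_z,\vartheta_{\bar z}]\bigr)\,dx\,dy . $$
Here $\partial_{\bar z}\vartheta_z$ is the Chern curvature along $X$,
which is bounded on $\sK$, and $\vartheta_{\bar z}$ is the $h$-adjoint
of $\vartheta_z$.  So
\begin{equation}
\label{eqn:tension}
|\tau|\leq C_h+C|\lambda|^{-2}\,|[\Phi,\Phi^*]|,
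\end{equation}
where the second constant does not depend on $h$.

It remains to choose $h$.  Let $\sK_0=\sK\cap\{\lambda=0\}$.  On
$X\times\sK_0$ let $\mu$ be the sum of the squared norms of the
eigenvalues of $\Phi$.  This is a continuous function, and
$|\Phi|_h^2\geq\mu$ for every $h$.  The Higgs fields are not nilpotent,
so $\int_X\mu$ has a positive lower bound on $\sK_0$.

Fix $\delta'\in(0,1)$.  At each point of $X\times\sK_0$ there is a
metric with $|\Phi|_h^2<\mu+\delta'$: put $\Phi$ in triangular form and
rescale the basis.  This inequality is an open condition, and
$|\Phi|_h^2$ is a geodesically convex function of $h$.  Taking
barycenters with respect to a partition of unity, and then extending
and smoothing, we get a smooth $h$ that satisfies the inequality on all
of $X\times\sK_0$.  In an $h$-unitary basis in which $\Phi$ is
triangular, its off-diagonal part has norm less than $\sqrt{\delta'}$.
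Hence $|[\Phi,\Phi^*]|\leq C\sqrt{\delta'}$ on $X\times\sK_0$.

By continuity, this bound and the lower bound for $\int_X|\Phi|^2$
persist, up to a factor of $2$, at points of $\sK$ where $|\lambda|$ is
small.  At these points we obtain (i), with $c_0$ independent of
$\delta'$.  We obtain (ii) from \eqref{eqn:tension} by taking $\delta'$
small.  The other points of $\sK$ form a compact set on which
$\lambda\neq0$, and they only affect $C_\delta$.
\end{proof}

Integrating the bound on $|\vartheta|$ along loops shows that traces of
monodromy are at most $e^{Cr}$.  Since traces generate $\C[\MB]$,
\begin{equation}
\label{eqn:traces}
\log|\phi|\leq C_\phi\,r\qquad\text{for each }\phi\in\C[\MB].
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:gaussian}]
Take $\delta=c_0/C_0$.  Give $E_p|_X$ the metric of Lemma
\ref{lem:metrics} and extend it to a standard metric $h$ over $N$.  On
the tori we have $\tau=0$ and $|\vartheta|\leq Cu$.  By Proposition
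\ref{prop:volume},
$$ \Psi(h)\geq c_0r^2-\tfrac16C_0\,\delta r^2-Cr-Cu
\geq\tfrac12c_0r^2-Cu . $$
The theorem follows from Proposition \ref{prop:curvature}(ii) and Lemma
\ref{lem:metrics}(iii).
\end{proof}

\section{The minimum principle: The connected case}
\label{sec:minimum}

We now assemble the results of the last three sections.  The function
$\Theta$ is defined only on the open variety $U$, and Lemma
\ref{lem:index} controls its Levi form only up to error terms.  A
single correction, depending on a large parameter, deals with both
problems.

\begin{proof}[Proof of Theorem \ref{thm:relative} (connected $X$,
$G=\SL_n$, $n\geq5$)]
Let $2b=\max_p\rk Y_p$.  Let $W$ be an irreducible component of
$\overline Y\cap\Gamma$ that meets $Y$, where $\overline Y$ is the
closure in $\MdR\times\MB$.  We regard $W$ as a closed analytic subset
of $\M$.  Let $A_1$ be its Zariski closure in $\MdR$, and write
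$\rk A_1=2a$.  The set $A^0=A_1\cap A$ is nonempty and open in $A_1$,
so $2a\leq\rk A$ by Corollary \ref{cor:rank}.  We assume that
$\dim W>a+b$ and derive a contradiction.

\smallskip\noindent\textbf{Passage to $U$.}
Apply Proposition \ref{prop:slice} to obtain $F$, $\chi$, $f$, $s$ and
$W'$, with $\dim W'>b$.  Let $Y'\subset\C^{l+1}\times\MB$ be the
Zariski closure of $(f,\chi)(W')$, and let $S\subset\C^{l+1}$ be the
Zariski closure of $f(W')$.  Both are irreducible.  The set
$$ \{(f(x),y)\ :\ x\in F^0,\ y\in Y_{\chi(x)}\} $$
is Zariski closed in $f(F^0)\times\MB$, and it contains the image of
the dense subset $W'\cap F^0$ of $W'$.  So a general fiber of $Y'\to S$
lies in a fiber of $Y$, and has rank at most $2b$.

Apply Proposition \ref{prop:bordism} to $Y'$, and apply the
construction of Section \ref{sec:index} to $U\to S$.  By taking local
coordinates in finitely many charts, we can find nonzero rational
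functions $x_j$ on $\overline U$ and $y_j$ on $\overline S$ such that
\begin{equation}
\label{eqn:logmetrics}
\Lambda\leq C\sum|d\log x_j|^2,\qquad
\Lambda'\leq C\sum|d\log y_j|^2
\end{equation}
wherever these functions are all finite and nonzero.  Replacing each
$y_j$ by its numerator and denominator, we may assume that the $y_j$
are polynomials in $f_0,\dots,f_l$.  Shrink $U$ so that it is an open
subset of $\overline U$ disjoint from the boundary, the $x_j$ and $y_j$
are units on $U$, and $U$ lies in an affine chart of the projective
embedding of $\overline U$.  Then $\omega$ is the Levi form of a smooth
function $u'$ on $U$ with $0\leq u'\leq Cu$.

The map $(f,\chi):W'\to Y'$ is proper, and it is an embedding where
$f_0\neq0$.  We may assume that $f_0$ divides $g$.  Then the preimage
$Z\subset U$ of $(f,\chi)(W')$ is a nonempty closed analytic set, and
it is a finite unbranched cover of $W'\cap\{g\neq0\}$.  In particular
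$Z$ has pure dimension greater than $b$, and $s$ is a nonvanishing
holomorphic section of $L^{-1}$ on $Z$.

\smallskip\noindent\textbf{The corrected function.}
Put $\xi_j=\log|x_j|$ and $\eta_j=\log|y_j|$.  By \eqref{eqn:traces}
and Proposition \ref{prop:slice}(iii), each element of $\C[Y']$ is at
most $e^{Cr}$ on $Z$.  For a large integer $k$, each $g^k\phi_j$ is
integral over $\C[Y']$, and so it satisfies a bound of the same kind.
Let $v=-2k\log|g|$, a pluriharmonic function on $U$.  Using also
Theorem \ref{thm:gaussian}, we have the following inequalities on $Z$:
\begin{equation}
\label{eqn:bounds}
\Theta(s)\geq cr^2-Cu,\quad v\geq u-Cr,\quad|\xi_j|\leq Cu,\quad
\eta_j\leq C\log r .
\end{equation}
Choose $\kappa>0$ with $\kappa\sum|\xi_j|\leq u/4$.  For $t\geq1$ define
$$ \Xi_t=\Theta(s)+tv-\sqrt t\,u'-\kappa t\sum_j\sqrt{t^2+\xi_j^2}
-t^{3/2}\sum_j\Bigl(\sqrt{t+\eta_j^2}+2\eta_j\Bigr). $$
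In what follows no constant depends on $t$.

We have
$\sqrt{t+\eta^2}+2\eta\leq\sqrt t-|\eta|+4\max(\eta,0)$.  So
\eqref{eqn:bounds} gives
$$ \Xi_t\geq\bigl(cr^2-Ctr-Ct^{3/2}\log r\bigr)
+\bigl(\tfrac34t-C\sqrt t\,\bigr)u+t^{3/2}\sum|\eta_j|-Ct^2 . $$
Since $\log r\leq\sqrt r$, Young's inequality shows that the first
bracket is at least $-Ct^2$.  For large $t$ we conclude that
\begin{equation}
\label{eqn:proper}
\Xi_t\geq\tfrac12tu+t^{3/2}\sum|\eta_j|-Ct^2\qquad\text{on }Z.
\end{equation}
As $u$ is proper, $\Xi_t$ attains its minimum on $Z$ at some point
$p_t$.  Evaluation at a fixed point of $Z$ shows that this minimum is
at most $Ct^2$.  By \eqref{eqn:bounds} and \eqref{eqn:proper},
\begin{equation}
\label{eqn:location}
|\xi_j(p_t)|\leq Ct,\qquad|\eta_j(p_t)|\leq C\sqrt t .
\end{equation}

\smallskip\noindent\textbf{The Levi form at the minimum.}
Extend $s$ to a nonvanishing holomorphic section on a neighborhood of
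$p_t$ in $U$.  This extends $\Xi_t$ to a smooth function there.  By
\eqref{eqn:location}, at $p_t$ we have
$$ \frac{d^2}{d\xi^2}\,t\sqrt{t^2+\xi^2}
=\frac{t^3}{(t^2+\xi^2)^{3/2}}\geq c,\qquad
\frac{d^2}{d\eta^2}\,t^{3/2}\sqrt{t+\eta^2}
=\frac{t^{5/2}}{(t+\eta^2)^{3/2}}\geq ct . $$
The functions $v$, $\xi_j$ and $\eta_j$ are pluriharmonic.  By
Proposition \ref{prop:curvature}(iii) and \eqref{eqn:logmetrics}, the
Levi form of $\Xi_t$ at $p_t$ is therefore at most
$$ Q-\epsilon\Lambda-\sqrt t\,\omega-ct\Lambda', $$
where $\epsilon>0$ is independent of $t$.  For large $t$, Lemma
\ref{lem:index} shows that it is negative definite on a subspace of
codimension $b$.

Choose a germ $U'\subset U$ of a complex submanifold through $p_t$
tangent to this subspace.  Then $-\Xi_t$ is strictly plurisubharmonic
on $U'$ near $p_t$.  The analytic set $U'\cap Z$ has dimension at least
$\dim Z-b\geq1$ at $p_t$, and on it $-\Xi_t$ has a maximum at $p_t$.
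This contradicts the maximum principle.
\end{proof}

\section{Disconnected surfaces and other groups}
\label{sec:general}

\subsection{Disconnected surfaces}

Let $X$ have components $X_1,\dots,X_k$.  Then $\M$ is the product of
their moduli spaces, the symplectic form is the sum of their forms, and
$\sL$ is the tensor product of their determinant bundles.  We define
$R$ and $\MHod$ as fiber products over the $\lambda$-line, so that
there is a single parameter $\lambda$.  We remove the Higgs bundles
that are nilpotent on every component.

Theorem \ref{thm:simpson} is a case of a general result on
$\C^*$-actions \cite[Thm.~11.2]{Sim97}.  Its hypotheses are that there
is a linearized ample bundle, that the fixed locus is complete, and
that every orbit has a limit at $0$.  These pass to the fiber product,
so we again obtain $\overline\M$.  Statement \eqref{eqn:hitchin} holds
for the product of the Hitchin maps.

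In Lemma \ref{lem:families}(ii) we use the product of the quotient
spaces.  In Proposition \ref{prop:bordism} we take one manifold $N_j$
for each $X_j$, over a common variety $U$, and we add their actions.
In Lemma \ref{lem:metrics} the integral $\int_X\mu$ is still positive,
because the Higgs field is non-nilpotent on at least one component.
The other arguments are unchanged, so Theorem \ref{thm:relative} holds
for disconnected $X$.

\subsection{Reductive groups}

Choose an embedding $G\subset\SL_n$ with $n\geq5$.  Its trace form is
nondegenerate on the Lie algebra of $G$, and we use it to define the
symplectic form.  The induced map $\iota:\M(G)\to\M(\SL_n)$ is
algebraic for both structures, and it is finite
(\cite[Part~II, Sec.~9]{Sim94}, \cite{Vin}).  For $Z\subset\M(G)$ we set
$\rk Z=\rk\iota(Z)$.  By Corollary \ref{cor:rank}, this is the generic
rank of the symplectic form whenever $Z$ is irreducible and meets the
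locus where that form is defined.

\begin{proof}[Proof of Theorem \ref{thm:relative} (general case)]
The set $(\iota\times\iota)(Y)$ is constructible and lies over
$\iota(A)$.  Each of its fibers is a finite union of sets $\iota(Y_p)$,
so it is closed and has rank at most $\max_p\rk Y_p$.  Partition
$\iota(A)$ into finitely many locally closed sets over which
$(\iota\times\iota)(Y)$ is closed, and apply the theorem for $\SL_n$ to
each of them.  The map $\iota\times\iota$ has finite fibers and takes
graph to graph, so the same bound holds for $Y\cap\Gamma$.
\end{proof}

Theorem \ref{thm:intersection} is the case $Y=A\times B$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Partition the projection of $Y$ to $\MdR$ into finitely many
irreducible locally closed sets $A_j$, over each of which the fibers
$Y_p$ have constant dimension.  For $p\in A_j$, Corollary
\ref{cor:rank} gives
$$ \rk A_j+\rk Y_p\leq\dim A_j+\dim Y_p\leq\dim Y . $$
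Now apply Theorem \ref{thm:relative} over each $A_j$.  For the second
statement, take $Y$ to be the Zariski closure of the part of $\Gamma$
over $W$.  Its dimension is the transcendence degree in question.
\end{proof}

\section{Opers, $3$-manifolds, and projective varieties}
\label{sec:applications}

For semisimple $G$, the opers on $X$ are parameterized by finitely many
affine spaces.  On each of them the holomorphic bundle is fixed, and
the connection depends in an affine way on the parameter \cite{BD}.
Tangent vectors are thus represented by $(1,0)$-forms, and Goldman's
form vanishes on them.  By Corollary \ref{cor:rank}, the Zariski
closure of $\sH_X$ in $\MdR$ has rank zero.

\begin{proof}[Proof of Theorem \ref{thm:opers}]
Consider a holomorphic family of representations of $\pi_1M$ of the
kind that defines $\sE_M$.  By Stokes' theorem, the Goldman forms of
the boundary components of $M$ add up to zero.  The characters on the
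tori are locally constant.  So the tori contribute nothing, by Lemma
\ref{lem:families}(i), whose proof applies in any genus.  Such families
cover an open subset of each component of $\sE_M$, so Corollary
\ref{cor:rank} gives $\rk\sE_M=0$.  By Theorem \ref{thm:intersection},
the set $\sH_X\cap\sE_M$ lies in a closed analytic subset of $\M$ of
dimension zero.
\end{proof}

\begin{cor}
\label{cor:independence}
Let $W$ be an irreducible analytic germ of dimension $k$ in the space
of $\SL_n$-opers on $X$.  Then $2k$ of the trace functions of the
monodromy are algebraically independent on $W$ over the field generated
by the affine coordinates of the oper.
\end{cor}

\begin{proof}
The map from opers to $\MdR$ is algebraic and has finite fibers
\cite{BD}.  Let $Y$ be the Zariski closure of the image of $W$ in
$\MdR\times\MB$, and let $A$ be the closure of its projection to
$\MdR$.  The field generated by the affine coordinates on $W$ is a
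finite extension of $\C(A)$.  So the transcendence degree of the traces
over this field is the dimension $e$ of a general fiber of $Y\to A$.
We have $\rk A=0$.  Theorem \ref{thm:relative}, applied over an open
subset of $A$ where the fibers have dimension $e$, gives $2k\leq e$.
\end{proof}

When $n=2$ and $W$ is open, this contains the theorem of Dumas and Kent
that Bers slices are Zariski dense \cite{DK}.

\begin{cor}
Theorem \ref{thm:main} holds for the moduli spaces of flat
$G$-connections on any connected smooth complex projective variety.
\end{cor}

\begin{proof}
There is a connected curve $X$ of genus at least two with a morphism to
the variety that is surjective on fundamental groups.  In dimension at
least two, take a complete intersection of high degree and use the
Lefschetz theorem.  For a curve, take a ramified double cover.
Pullback to $X$ is algebraic for both structures, and it is a closed
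embedding of character varieties.  Apply Theorem \ref{thm:main} to the
image of $Y$.
\end{proof}

\end{document}
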